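\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill$\bullet$\vspace{0.25cm}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\G{{\mathbb G}}
\def\Cov{{\rm Cov}}
\def\diam{{\rm diam}\,}
\def\Log{{\rm Log}\,}
\def\eps{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{\indent Lemma}
\newtheorem{defin}{\indent Definition}
\newtheorem{rem}{\indent Remark}

\title{Decimation of the Ising model is analytic at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer two questions about the Ising ferromagnet on $\Z^d$, $d\geq2$, when its
spins are only partly observed. The first is whether the Griffiths--Pearce--Israel
pathologies of decimation reach the critical point. They do not. In every dimension
and for every spacing, the decimated interaction exists, decays exponentially and
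depends analytically on the original interaction in a neighborhood of the critical
point. The second question is where the pathologies begin. In zero field, all
decimations of the model are Gibbsian if and only if $\beta\le\beta_c$. The same
condition decides whether the model remains Gibbsian at all times under independent
spin flips. For spacing two we identify the exact threshold. On the square lattice
the decimated field is Gibbsian if and only if $\cosh 2\beta\le1+\sqrt2$.
\end{abstract}

\section{Introduction}

The renormalization group explains critical phenomena by iterating a map on
interactions. Its basic assumption is that this map is regular at the critical point,
so that singularities come only from the iteration. The simplest such map is
decimation, which keeps the spins of a sublattice $b\Z^d$ and sums over the others.
Griffiths and Pearce (1979) and Israel (1981) gave reasons to doubt the assumption.
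Van Enter, Fern\'andez and Sokal (1993) then proved that at low temperature the
decimated Ising measure is not Gibbsian, so that the map is not even defined. For
Potts models with many states this happens also above the transition temperature, see
van Enter, Fern\'andez and Koteck\'y (1995). These works left open what happens at the
critical point of the Ising model.

Most positive results stay away from that point. Israel (1981) treats high
temperatures. Martinelli and Olivieri (1993, 1995) assume that the original model is
strongly mixing and take the spacing large. The closest earlier work is Haller and
Kennedy (1996). They show that the renormalized interaction exists if the hidden spins
are strongly mixing uniformly in the observed ones. For decimation they verify this
when $d=b=2$ and $\beta<1.36\,\beta_c$. To our knowledge this is the only decimation
of $\Z^d$ which has been controlled at $\beta_c$. Even in this case a gap remained,
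since the pathology is known only for $\cosh2\beta>1+\sqrt2$, that is, above about
$1.73\,\beta_c$. There is a similar gap for the Ising model subjected to independent
spin flips. Van Enter, Fern\'andez, den Hollander and Redig (2002) prove that in zero
field it remains Gibbsian forever if $\beta$ is small, and that it loses this property
if $\beta$ is large.

Our setting resembles that of Cassandro, Galves and L\"ocherbach (2012). In a partially
observed Markov field, a site whose spin is revealed becomes a boundary condition for
the hidden field and no longer transmits information. In their model the revealed
sites form circuits, and the range of the observed conditional probabilities is
decided by a percolation problem on the remaining sites.

The sites revealed by a decimation are isolated and never form a circuit. Do they
still screen enough at the critical point? And can their values, which act on the
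hidden spins as fields of both signs, destroy the gain? We show that deleting the
revealed sites makes the critical random-cluster model strictly subcritical. An
inequality of Ding, Song and Sun (2023), which is essential here, shows that no choice
of the revealed values does worse than deletion. Together with an induction on complex
partition functions, this gives Theorem \ref{theo:analytic}: decimation is analytic
near the critical interaction, in all finite range directions, ferromagnetic or not.

The neighborhood obtained in this way depends on the spacing, and Theorem
\ref{theo:sharp} shows that it has to. For every $\beta>\beta_c$ the Gibbs property is
lost under sparse decimations, and also after a long period of spin flips. For
$\beta\le\beta_c$ it is never lost. The proof for $\beta>\beta_c$ is a Peierls
argument on large blocks. Theorem \ref{theo:two} closes the gap for $b=2$. We obtain no
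result for the majority rule or for other rules involving whole blocks, for which the
hidden system is in general not a ferromagnet.

Section \ref{sec:def} contains the definitions and the statements. Sections
\ref{sec:analytic}, \ref{sec:sharp} and \ref{sec:two} contain the proofs of the three
theorems, in the same order.

\section{Definitions, notation and main results}\label{sec:def}

Throughout, $d\geq2$ and $A=\{-1,1\}$. We write $|x|$ for the supremum norm on $\Z^d$,
$x\sim y$ for nearest neighbors, and $B_n=\{x:|x|\le n\}$. For $\sigma\in A^{\Z^d}$, the
configuration $\sigma^x$ is obtained by flipping the spin at $x$.

\begin{defin}
An interaction is a family $\Phi=(\Phi_X)$, indexed by the finite sets $X\subset\Z^d$,
where $\Phi_X$ is a function of $\sigma_X$ and $\sum_{X\ni x}\|\Phi_X\|_\infty<\infty$
for all $x$. A probability measure is a Gibbs measure for a real interaction $\Phi$ if,
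for every finite $\Lambda$, the conditional law of $\sigma_\Lambda$ given the other
spins is proportional to $\exp\sum_{X\cap\Lambda\ne\emptyset}\Phi_X(\sigma)$.
\end{defin}

It is enough to check this when $\Lambda$ is a single site, see Theorem 1.33 of Georgii
(1988).

\begin{defin}
A probability measure on $A^{\Z^d}$ is Gibbsian if, at each site, the conditional
probabilities of the spin given all the others have a continuous and strictly positive
version.
\end{defin}

By Kozlov (1974), these are exactly the measures which are Gibbs for some interaction.

The Ising interaction $\Phi^{\beta,h}$, with $\beta>0$ and $h\in\R$, consists of the
terms $\beta\sigma_x\sigma_y$ for $x\sim y$ and $h\sigma_x$. Its critical inverse
temperature is $\beta_c=\beta_c(d)$. We consider two ways of observing a random field.

\begin{defin}
Let $\sigma$ have law $\mu$. For an integer $b\geq2$, the decimated measure $D_b\mu$ is
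the law of $\tau=(\sigma_{bi})_{i\in\Z^d}$. For $t>0$, the heated measure $H_t\mu$ is
the law of the configuration $\tau$ obtained from $\sigma$ by letting the spins flip
independently at rate one during a time $t$.
\end{defin}

For a translation invariant, possibly complex, interaction and for $a\geq0$, put
$$\|\Phi\|_a=\sum_{X\ni0}e^{a\,\diam X}\,\|\Phi_X\|_\infty .$$
Let ${\cal E}_a$ be the Banach space defined by this norm. Let ${\cal B}_r$ be the
finite dimensional subspace of the interactions with $\Phi_X=0$ whenever $\diam X>r$.

\begin{theo}\label{theo:analytic}
For every $d\geq2$ and $b\geq2$ there exists $\beta_b>\beta_c$ with the following
property. Let $\beta<\beta_b$, $h\in\R$ and $r\geq1$. Then there are $\eps,a>0$ and a
holomorphic map
$${\cal R}:\{U\in{\cal B}_r:\|U\|_0<\eps\}\longrightarrow{\cal E}_a$$
such that, for real $U$, the interaction ${\cal R}(U)$ is real, and $D_b\mu$ is a Gibbs
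measure for ${\cal R}(U)$ whenever $\mu$ is a Gibbs measure for $\Phi^{\beta,h}+U$.
\end{theo}

Since $n$ decimations of spacing $b$ make one of spacing $b^n$, the theorem applies at
the critical point to every iterate of the transformation. The next result shows that
$\beta_b$ must tend to $\beta_c$ as $b\to\infty$.

\begin{theo}\label{theo:sharp}
Let $\mu$ be any Gibbs measure for $\Phi^{\beta,0}$.\\
1. If $\beta\le\beta_c$, then $D_b\mu$ and $H_t\mu$ are Gibbsian for all $b\geq2$ and
all $t>0$.\\
2. If $\beta>\beta_c$, there are $b_0,t_0<\infty$, depending only on $d$ and $\beta$,
such that $D_b\mu$ is not Gibbsian for any $b\geq b_0$, and $H_t\mu$ is not Gibbsian for
any $t\geq t_0$.
\end{theo}

The sites hidden by decimation form the perforated lattice
$$\G_b=\Z^d\setminus b\Z^d ,$$
which is a connected subgraph of $\Z^d$. For $b=2$ it determines the threshold exactly.

\begin{theo}\label{theo:two}
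Let $\mu$ be any Gibbs measure for $\Phi^{\beta,0}$. Then $D_2\mu$ is Gibbsian if and
only if the zero field Ising model on $\G_2$ has a unique Gibbs measure at inverse
temperature $\beta$. For $d=2$, this holds if and only if
$$\cosh2\beta\le1+\sqrt2 .$$
\end{theo}

The new part of Theorem \ref{theo:two} is the sufficiency of the condition. Its
necessity is the argument of Israel (1981) and van Enter, Fern\'andez and Sokal (1993).

We now recall the results on which the proofs depend. For a finite graph $\Lambda$ and
a field $g:\Lambda\to\R$, let $\langle\cdot\rangle_{\Lambda,g}$ be the expectation for
the weights $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+\sum_xg_x\sigma_x)$ on
$A^\Lambda$. Ding, Song and Sun (2023, Theorem 1.1 and Corollary 1.3) prove that for
every $g$, of arbitrary signs, and every field $k\geq0$,
\begin{align}
\langle\sigma_x\rangle_{\Lambda,g+k}-\langle\sigma_x\rangle_{\Lambda,g-k}
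&\le2\langle\sigma_x\rangle_{\Lambda,k},\label{eq:dss1}\\
\langle\sigma_x\sigma_y\rangle_{\Lambda,g}
-\langle\sigma_x\rangle_{\Lambda,g}\langle\sigma_y\rangle_{\Lambda,g}
&\le\langle\sigma_x\sigma_y\rangle_{\Lambda,0}.\label{eq:dss2}
\end{align}
On $\Z^d$ in zero field, the two-point function decays exponentially for
$\beta<\beta_c$, by Aizenman, Barsky and Fern\'andez (1987). The Gibbs measure is still
unique at $\beta_c$, by Yang (1952) for $d=2$, Aizenman, Duminil-Copin and Sidoravicius
(2015) for $d=3$, and Aizenman and Fern\'andez (1986) for $d\geq4$. We use freely the
FKG, Griffiths and GHS inequalities and the random-cluster representation, see Friedli
and Velenik (2017) and Grimmett (2006). Two further results are stated in Section
\ref{sec:sharp}, where they are needed.

\section{Proof of Theorem \ref{theo:analytic}}\label{sec:analytic}

We first show that the hidden spins are strongly mixing, whatever the observed spins
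are. We then extend this to complex interactions, and finally we construct ${\cal R}$.

The first lemma measures the screening produced by the revealed sites. It is a strict
inequality of the kind proved by Aizenman and Grimmett (1991) and by Bezuidenhout,
Grimmett and Kesten (1993). We give a direct proof.

\begin{lem}\label{lem:strict}
There are $\beta_b>\beta_c$ and $C,c>0$ such that, for all $\beta\le\beta_b$, all finite
$\Lambda\subset\G_b$ and all $x,y\in\Lambda$,
$$\langle\sigma_x\sigma_y\rangle_{\Lambda,0}\le Ce^{-c|x-y|}.$$
\end{lem}

\begin{proof}
Take a large torus whose side is a multiple of $b$. Call an edge special if it has an
endpoint in $b\Z^d$. Give the coupling $J'$ to the special edges and $J$ to the others,
with $J,J'\in[\beta_c/4,2\beta_c]$. Let $\phi$ be the associated random-cluster
measure, with $q=2$ and $p_e=1-e^{-2J_e}$. Let $I$ be the indicator of the event that
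$x$ and $y$ are connected. The two-point function is $G(J,J')=\phi(I)$, and
\begin{equation}\label{eq:russo}
\frac{\partial\phi(I)}{\partial J_e}=\frac2{p_e}\,\Cov(I,\omega_e)\geq0 .
\end{equation}

Let $e,f$ be two edges of the same unit square. The FKG inequality holds conditionally
on $\omega_e$. Hence, by the formula of total covariance,
\begin{equation}\label{eq:chain}
\Cov(I,\omega_f)\geq\Cov\big(\phi(I|\omega_e),\phi(\omega_f|\omega_e)\big)
=\frac{\Cov(\omega_e,\omega_f)}{{\rm Var}(\omega_e)}\,\Cov(I,\omega_e).
\end{equation}
To bound $\Cov(\omega_e,\omega_f)$ from below, condition on all the other edges. The
conditional means of $\omega_e$ and $\omega_f$ are increasing functions, so their
covariance is nonnegative. The conditional covariance is nonnegative as well. With
probability bounded away from zero, the two remaining edges of the square are open and
all edges outside the square which touch it are closed. In that case opening one or
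both of $e,f$ lowers the number of clusters by exactly one. The conditional law of
$(\omega_e,\omega_f)$ is then a product law in which the weight of $(1,1)$ has been
doubled, and its covariance is bounded away from zero. Thus
$\Cov(\omega_e,\omega_f)\geq c(d)>0$.

Every edge is linked to a special edge by a chain of unit squares of bounded length.
Iterating (\ref{eq:chain}) along these chains and summing (\ref{eq:russo}), we get
$\partial_JG\le K\,\partial_{J'}G$ with a constant $K=K(d,b)\geq1$. Put
$s_0=\beta_c/(8K)$. Then $s\mapsto G(\beta_c+s_0-s,\,\beta_c/4+Ks)$ is nondecreasing on
$[0,2s_0]$, and therefore
$$G(\beta_c+s_0,\beta_c/4)\le G(\beta_c-s_0,\beta_c/2)\le G(\beta_c-s_0,\beta_c-s_0).$$
Set $\beta_b=\beta_c+s_0$. By Griffiths' inequality the left side is at least
$\langle\sigma_x\sigma_y\rangle_{\Lambda,0}$. As the torus grows, the right side tends
to the two-point function of $\Z^d$ at $\beta_c-s_0$, which decays exponentially.
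\end{proof}

For the rest of this section fix $\beta<\beta_b$, $h$ and $r$. Constants may depend on
them, and on $d$ and $b$. Let $\mu_\Lambda^\eta$ be the Ising measure for
$\Phi^{\beta,h}$ on the configurations equal to $\eta$ outside $\Lambda$. When
$\Lambda\subset\G_b$, the observed spins are part of the boundary condition $\eta$.

\begin{lem}\label{lem:mixing}
There are $C_1,c>0$ such that, for all finite $S\subset\Lambda\subset\G_b$, all $\eta$
and all $y\notin\Lambda$, the laws of $\sigma_S$ under $\mu_\Lambda^\eta$ and
$\mu_\Lambda^{\eta^y}$ are at total variation distance at most
$C_1|S|e^{-c\,{\rm dist}(y,S)}$.
\end{lem}

\begin{proof}
The measure $\mu_\Lambda^\eta$ is of the form $\langle\cdot\rangle_{\Lambda,g}$.
Changing $\eta_y$ from $-1$ to $+1$ raises $g$ by $2\beta$ at the neighbors of $y$ in
$\Lambda$. Raise it linearly, and bound the derivative of the mean of $\sigma_x$ by
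(\ref{eq:dss2}) and Lemma \ref{lem:strict}. This mean increases by at most
$4d\beta Ce^{-c(|x-y|-1)}$. In a monotone coupling of the two measures, the probability
of a disagreement at $x$ is half of the increase. Now sum over $x\in S$.
\end{proof}

Let $U\in{\cal B}_r$ be complex. Given a finite set $\Omega\subset\Z^d$, write
$$H=\sum_{X\cap\Omega\ne\emptyset}\Phi^{\beta,h}_X,\qquad
V=\sum_{X\cap\Omega\ne\emptyset}U_X .$$
For $\Lambda\subset\Omega\cap\G_b$, let $Z_\Lambda(\eta)$ be the sum of $e^{H+V}$ over
the configurations equal to $\eta$ outside $\Lambda$. Let $Z^0_\Lambda(\eta)$ be the
same sum for $U=0$, and put
$$\rho_\Lambda(\eta)=Z_\Lambda(\eta)/Z^0_\Lambda(\eta)=\mu_\Lambda^\eta(e^V).$$
Choose an integer $\ell>2r$ large enough, and then $\delta$ and $\eps$, so that
\begin{equation}\label{eq:constants}
N=|B_\ell|,\quad \theta:=C_1Ne^{-c(\ell-r)}\le\frac1{100N},\quad
\delta=\frac1{100N},\quad \eps=\frac\delta{100N}.
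\end{equation}
From now on $\|U\|_0<\eps$. All estimates are uniform in $U$, $\Omega$, $\Lambda$ and
$\eta$. The next two lemmas are a version of the theorem of Dobrushin and Shlosman
(1987) that strong mixing implies complete analyticity. We prove them because mixing is
available here only in subsets of $\G_b$. We write $\Log$ for the principal logarithm.

\begin{lem}\label{lem:zeros}
We have $\rho_\Lambda(\eta)\ne0$, and
$|\Log(\rho_\Lambda(\eta^y)/\rho_\Lambda(\eta))|\le\delta$ for every site $y$.
\end{lem}

\begin{proof}
We use induction on $|\Lambda|$. If $\Lambda$ is empty, then $\rho_\Lambda=e^V$, and a
flip changes $V$ by at most $2\eps$. Otherwise pick $x\in\Lambda$. Then
$\rho_\Lambda(\eta)$ is a convex combination of $\rho_{\Lambda\setminus x}(\eta)$ and
$\rho_{\Lambda\setminus x}(\eta^x)$. These numbers are nonzero and make an angle of at
most $\delta$, so $\rho_\Lambda(\eta)\ne0$.

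The second claim is trivial for $y\in\Lambda$. For $y\notin\Lambda$, put
$$\Delta=\Lambda\cap(y+B_\ell),\qquad\Lambda'=\Lambda\setminus\Delta,\qquad
S=\{x\in\Delta:|x-y|>\ell-r\}.$$
Write $V=V_1+V_2$, where $V_1$ collects the terms with $X\subset y+B_\ell$. Then
$|V_1|\le\eps N$, and no term of $V_2$ involves a site of $y+B_{\ell-r}$. Hence, for
$\sigma$ equal to $\eta$ outside $\Lambda\cup\{y\}$,
$$\rho_{\Lambda'}(\sigma)=e^{V_1(\sigma)}\,W(\sigma_S),$$
where $W=\mu^\sigma_{\Lambda'}(e^{V_2})$ is nonzero and depends only on $\sigma_S$. If
$S$ is not empty, the induction hypothesis applies to $\Lambda'$. It shows that a flip
in $S$ multiplies $W$ by $e^\zeta$ with $|\zeta|\le\delta+2\eps\le2\delta$. In all cases
we can therefore write $W=W_0e^{w(\sigma_S)}$, with a constant $W_0\ne0$ and
$|w|\le2\delta N=1/50$. Conditioning on $\sigma_\Delta$ gives
\begin{equation}\label{eq:split}
\rho_\Lambda(\xi)=W_0\,\mu_\Lambda^\xi(e^{V_1+w}),\qquad\xi\in\{\eta,\eta^y\}.
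\end{equation}
Both expectations are within $1/40$ of $1$. Removing $V_1$ changes each of them by at
most $2\eps N$. By Lemma \ref{lem:mixing}, the two expectations of $e^w$ differ by at
most $2\theta\|e^w-1\|_\infty\le5\theta\delta N$. So the two expectations in
(\ref{eq:split}) differ by at most $4\eps N+5\theta\delta N\le\delta/10$, which
completes the induction.
\end{proof}

By this lemma,
$$L_y(\Lambda,\eta)=\log\frac{Z^0_\Lambda(\eta^y)}{Z^0_\Lambda(\eta)}
+\Log\frac{\rho_\Lambda(\eta^y)}{\rho_\Lambda(\eta)}$$
is a logarithm of $Z_\Lambda(\eta^y)/Z_\Lambda(\eta)$. It is uniformly bounded and
holomorphic in $U$, and its imaginary part is at most $\delta$ in absolute value. Let
$v_n$ be the supremum of $|L_z(\Lambda,\eta^y)-L_z(\Lambda,\eta)|$ over all
$U,\Omega,\Lambda,\eta$ and all $y,z$ with $|y-z|\geq n$.

\begin{lem}\label{lem:decay}
The sequence $v_n$ decays exponentially.
\end{lem}

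\begin{proof}
The difference vanishes if $y$ or $z$ lies in $\Lambda$, so assume that neither does.
The ratio $Z^0_\Lambda(\eta^z)/Z^0_\Lambda(\eta)$ is the mean under $\mu_\Lambda^\eta$ of
$e^{H(\sigma^z)-H(\sigma)}$. This function involves only $z$ and its neighbors, and is
bounded away from $0$ and $\infty$. Lemmas \ref{lem:mixing} and \ref{lem:zeros} thus
give $v_n\le Ce^{-cn}+2\delta$. Choose $n_0\geq2$ with $v_{n_0}\le3\delta$. It is enough
to prove that
\begin{equation}\label{eq:contract}
v_{n+\ell}\le v_n/2\qquad\mbox{for }n\geq n_0 .
\end{equation}

Let $|y-z|\geq n+\ell$, and keep the notation of the previous proof. For $\sigma$ equal
to $\eta$ outside $\Lambda\cup\{y\}$, the ratio
$Z_{\Lambda'}(\sigma^z)/Z_{\Lambda'}(\sigma)$ depends only on $\sigma_S$, because the
terms of $H+V$ contained in $y+B_\ell$ cancel. A flip in $S$ changes its logarithm
$L_z(\Lambda',\sigma)$ by at most $v_n$. Hence this ratio equals
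$\kappa(1+\chi(\sigma_S))$, with a constant $\kappa\ne0$ and
$\|\chi\|_\infty\le2Nv_n\le0.06$. Summing over $\sigma_\Delta$, we obtain for
$\xi\in\{\eta,\eta^y\}$
$$\frac{Z_\Lambda(\xi^z)}{Z_\Lambda(\xi)}=\kappa\,(1+m_\xi),\qquad
m_\xi=\frac{\mu_\Lambda^\xi(e^{V_1+w}\chi)}{\mu_\Lambda^\xi(e^{V_1+w})}.$$
Compare the two values of $\xi$ as before, by removing $V_1$ and applying Lemma
\ref{lem:mixing}. The numerators differ by at most $(4\eps N+3\theta)\|\chi\|_\infty$.
The denominators differ by at most $4\eps N+3\theta$ and are within $1/40$ of $1$.
Consequently
$$|m_\xi|\le0.07,\qquad|m_\eta-m_{\eta^y}|\le3(4\eps N+3\theta)\|\chi\|_\infty .$$
The number $L_z(\Lambda,\eta^y)-L_z(\Lambda,\eta)$ has imaginary part at most $2\delta$
in absolute value, so it equals $\Log(1+m_{\eta^y})-\Log(1+m_\eta)$. Its modulus is
therefore at most
$$4(4\eps N+3\theta)\cdot2Nv_n=(32\eps N^2+24\theta N)\,v_n\le v_n/2,$$
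by (\ref{eq:constants}). This proves (\ref{eq:contract}).
\end{proof}

We can now construct the decimated interaction.

\medskip\noindent{\bf Proof of Theorem \ref{theo:analytic}.}
Take $\Omega=B_m$ and $\Lambda_m=B_m\cap\G_b$. For $\tau\in A^{\Z^d}$, let $\eta(\tau)$
be equal to $\tau_j$ at each site $bj$ and to $+1$ on $\G_b$. For $bi\in B_m$ put
$$E_i^m(\tau)=L_{bi}(\Lambda_m,\eta(\tau)).$$
By Lemma \ref{lem:decay}, changing $\eta(\tau)$ arbitrarily outside $B_m$ changes this
number by at most
\begin{equation}\label{eq:tail}
\sum_{z\notin B_m}v_{|z-bi|},
\end{equation}
which tends to $0$ as $m\to\infty$.

Suppose first that $U$ is real. For $m'>m$, the number $\exp E_i^{m'}(\tau)$ is an
average of numbers $\exp L_{bi}(\Lambda_m,\eta)$ with $\eta=\eta(\tau)$ on $B_m$. So
$E_i^m$ converges uniformly to a continuous function $E_i$. Let $\mu$ be a Gibbs measure
for $\Phi^{\beta,h}+U$. Condition on the spins outside $B_m$ and on all observed spins
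except $\tau_i$. The odds of $\tau^i$ against $\tau$ are then again of the form
$\exp L_{bi}(\Lambda_m,\eta)$. Average the corresponding conditional probabilities over
the hidden spins, and let $m\to\infty$. By (\ref{eq:tail}),
\begin{equation}\label{eq:version}
D_b\mu\,(\tau_i\mid\tau_j,\ j\ne i)=\frac1{1+e^{E_i(\tau)}}\qquad\mbox{almost surely.}
\end{equation}
In particular $D_b\mu$ has full support. Choosing $\mu$ translation invariant, we see
that $E_i=E_0\circ T_i$, where $(T_i\tau)_j=\tau_{i+j}$.

For complex $U$ and fixed $\tau$, the functions $U\mapsto E_0^m(\tau)$ are holomorphic
and uniformly bounded on the ball $\|U\|_0<\eps$, and they converge at its real points.
By Vitali's theorem they converge on the whole ball to a holomorphic function
$E_0(\tau)$. Lemma \ref{lem:decay} provides $C,\gamma>0$ such that, uniformly in $U$,
\begin{equation}\label{eq:holder}
|E_0(\tau)-E_0(\tau')|\le Ce^{-\gamma n}\qquad\mbox{if }\tau=\tau'\mbox{ on }B_n .
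\end{equation}

We pass from $E_0$ to an interaction by telescoping, as in Sullivan (1973) and Kozlov
(1974). Let $\hat\tau$ be obtained from $\tau$ by setting to $+1$ all spins which
precede the origin in lexicographic order. Put
$$u(\tau)=-1_{\{\tau_0=-1\}}\,E_0(\hat\tau).$$
Let $u_n(\tau)$ be the value of $u$ at the configuration equal to $\tau$ on $B_n$ and to
$+1$ elsewhere, and let $u_{-1}=0$. Define $\Psi={\cal R}(U)$ by
$$\Psi_{i+B_n}=(u_n-u_{n-1})\circ T_i,\qquad i\in\Z^d,\ n\geq0,$$
and $\Psi_X=0$ for all other $X$. By (\ref{eq:holder}),
$\|\Psi_{i+B_n}\|_\infty\le C'e^{-\gamma n}$. For each $n$, the terms of size $n$ define
a holomorphic map of $U$ into a finite dimensional space. For $a<\gamma/2$ the series of
these maps converges uniformly in ${\cal E}_a$. So ${\cal R}$ is holomorphic.

Finally let $U$ be real, so that $\Psi$ is real. Suppose that $\tau$ has finitely many
minus spins, and flip them one at a time in lexicographic order. This gives
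$$\sum_X\Psi_X(\tau)=\sum_iu(T_i\tau)
=\lim_{m\to\infty}\log\frac{Z_{\Lambda_m}(\eta(\tau))}{Z_{\Lambda_m}(\eta(+))},$$
where $+$ is the constant configuration. Hence, for such $\tau$,
$$\sum_{X\ni i}\big[\Psi_X(\tau^i)-\Psi_X(\tau)\big]=E_i(\tau).$$
Both sides are continuous, so the identity holds for every $\tau$. Together with
(\ref{eq:version}), it says that $D_b\mu$ is a Gibbs measure for $\Psi$.
\hfill$\bullet$

\section{Proof of Theorem \ref{theo:sharp}}\label{sec:sharp}

In this section $h=0$, and $\nu$ denotes either $D_b\mu$ or $H_t\mu$. In both cases,
given the observation $\tau$, the hidden spins form an Ising model on a connected graph
$\G$ with a field $g^\tau$. The graph, the field and a function $f$ are as follows:
$$\begin{array}{llll}
\mbox{decimation:}&\G=\G_b,&g^\tau_x=\beta\sum_{i:\,bi\sim x}\tau_i,
&f=\exp\big(2\beta\sum_{x\sim0}\sigma_x\big),\\[4pt]
\mbox{heating:}&\G=\Z^d,&g^\tau_x=\lambda\tau_x,&f=\exp(2\lambda\sigma_0).
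\end{array}$$
Here $\tanh\lambda=e^{-2t}$, so that the probability of $\tau_x$ given $\sigma_x$ is
$e^{\lambda\tau_x\sigma_x}/(2\cosh\lambda)$. Note that $\lambda\to0$ as $t\to\infty$.

Let $\pi_n^{\xi,\tau}$ be the Ising measure on $\G\cap B_n$ with field $g^\tau$ and
boundary condition $\xi$ on $\G\setminus B_n$. Condition on $\tau_i$, $i\ne0$, and on
the hidden spins $\xi$ outside $B_n$. The odds of $\tau_0=+1$ against $\tau_0=-1$ are
then
\begin{equation}\label{eq:odds}
\pi_n^{\xi,\tau}(f),\qquad\mbox{computed with }\tau_0=-1 .
\end{equation}
This number involves finitely many coordinates of $\tau$, and it is bounded away from
$0$ and $\infty$. The conditional probability under $\nu$ is obtained by averaging the
corresponding probabilities over $\xi$.

Let $\alpha$ be the alternating configuration $\alpha_i=-(-1)^{i_1+\dots+i_d}$. The
second part of the next lemma is the phase selection mechanism of Israel (1981) and van
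Enter, Fern\'andez and Sokal (1993).

\begin{lem}\label{lem:criterion}
1. If the zero field Ising model on $\G$ has a unique Gibbs measure, then $\nu$ is
Gibbsian.\\
2. If the Ising model on $\G$ with field $g^\alpha$ has more than one Gibbs measure,
then $\nu$ is not Gibbsian.
\end{lem}

\begin{proof}
For item 1, apply (\ref{eq:dss1}) on $\G\cap B_n$ with $g=g^\tau$, and with $k_x$ equal
to $\beta$ times the number of neighbors of $x$ in $\G\setminus B_n$. It shows that
$\pi_n^{+,\tau}(\sigma_x)-\pi_n^{-,\tau}(\sigma_x)$ is at most twice the zero field
magnetization at $x$ with plus boundary condition. By uniqueness this tends to $0$. A
monotone coupling then gives $\pi_n^{+,\tau}(f)-\pi_n^{-,\tau}(f)\to0$, uniformly in
$\tau$. Since $f$ is increasing, (\ref{eq:odds}) lies between these two numbers, and the
intervals they define decrease with $n$. So the conditional probability of $\tau_0$ has
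a version which is a uniform limit of local functions and is strictly positive. The
same argument applies at every site.

For item 2 we need two facts. First, consider the maximal and minimal Gibbs measures
for a finite field $g$ on $\G$, and couple them monotonically. If the two
configurations agree almost surely at one site $x$, then the measures coincide. Indeed,
they give the same mean to $\tanh(g_x+\beta\sum_{y\sim x}\sigma_y)$, where the sum is
over the neighbors in $\G$. This function is strictly increasing in each of these
spins, so the configurations also agree at the neighbors of $x$. The claim follows
because $\G$ is connected.

Second, the field $g^+$ produced by $\tau\equiv+1$ has a unique Gibbs measure. We argue
as in Preston (1974). This field is periodic, nonnegative and not identically zero. By
the GHS inequality, the finite volume pressure with free boundary condition and field
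$sg^+$ has a concave derivative in $s>0$. The limiting pressure is therefore
differentiable at $s=1$. It follows that the maximal and minimal Gibbs measures, which
are periodic, give the same mean to the sum of $g^+_x\sigma_x$ over a period. They thus
have the same magnetization at a site with $g^+_x>0$, and the first fact applies.

Now let $\pi^+\ne\pi^-$ be the maximal and minimal Gibbs measures for $g^\alpha$. By the
first fact,
$$3\Gamma:=\pi^+(f)-\pi^-(f)>0 .$$
Let $\tau^{n,\pm}$ be equal to $\alpha$ on $B_n$ and to $\pm1$ elsewhere. The field
produced by $\tau^{n,+}$ differs from $g^+$ at finitely many sites, so it also has a
unique Gibbs measure. This field is at least $g^\alpha$, so its Gibbs measure dominates
$\pi^+$. Hence, for $m$ large enough,
$$\pi_m^{\xi,\tau^{n,+}}(f)\geq\pi^+(f)-\Gamma\qquad\mbox{for all }\xi .$$
By (\ref{eq:odds}), the conditional odds of $\tau_0=+1$ under $\nu$ are at least
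$\pi^+(f)-\Gamma$ almost everywhere on a cylinder containing $\tau^{n,+}$. In the same
way they are at most $\pi^-(f)+\Gamma$ almost everywhere on a cylinder containing
$\tau^{n,-}$. The measure $\nu$ has full support, so a continuous version would satisfy
these two bounds at $\tau^{n,+}$ and $\tau^{n,-}$. This is impossible, since both
sequences converge to $\alpha$.
\end{proof}

It remains to produce a phase transition in the field $g^\alpha$ for every
$\beta>\beta_c$. Fix such a $\beta$. Let $\phi^\xi_{B_{2k}}$ be the random-cluster
measure on $B_{2k}$ with $q=2$, $p=1-e^{-2\beta}$ and boundary condition $\xi$. Call
$B_k$ regular if the configuration restricted to $B_k$ has a cluster which touches all
$2d$ faces and contains every open path of $B_k$ with diameter at least $k$. There are
$C,c>0$ such that
\begin{equation}\label{eq:pisztora}
\phi^\xi_{B_{2k}}(B_k\mbox{ is regular})\geq1-Ce^{-ck}\qquad\mbox{for all $k$ and }\xi .
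\end{equation}
For $d\geq3$ this follows from Pisztora (1996) and Bodineau (2005), see also
Duminil-Copin, Goswami and Raoufi (2020). For $d=2$ it follows from planar duality and
exponential decay in the subcritical dual model. We also need that
\begin{equation}\label{eq:arm}
\vartheta:=\inf_{k,\xi}\phi^\xi_{B_{2k}}(0\leftrightarrow\partial B_k)>0 .
\end{equation}
To see this, choose $k_0$ so that, for all $k$, the boxes $B_j$ with $k_0\le j\le k$ are
all regular with probability at least $1/2$. Their crossing clusters are then nested,
and they connect $B_{k_0}$ to $\partial B_k$. By the FKG inequality, opening all edges
of $B_{k_0}$ costs only a constant factor.

\begin{defin}
For an integer $L$, the blocks are the sets $Q_j=Lj+\{0,\dots,L\}^d$. A block is good,
with sign $s_j=\pm1$, if the sum of the spins on each of its $2d$ faces is nonzero and
has the sign $s_j$. Otherwise it is bad, and $s_j=0$.
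\end{defin}

Two adjacent blocks share a face. If both are good, they have the same sign.

\begin{lem}\label{lem:bad}
There are numbers $z_L$, tending to $0$ as $L\to\infty$, with the following property.
On any torus of side $4LM$, the zero field Ising measure gives probability at most
$z_L^{\,n}$ to the event that all the $n=(4M)^d$ blocks are bad.
\end{lem}

\begin{proof}
We generate the spins by giving independent uniform signs to the clusters of a
random-cluster configuration $\omega$. Let $L$ be large and $k=\lfloor\sqrt L\rfloor$.
Call a site $x$ long if it is connected to the boundary of $x+B_k$. Let $F_j$ be the
event that
\begin{itemize}
\item[(a)] all boxes $x+B_k$ with $x\in Q_j$ are regular;
\item[(b)] on each face of $Q_j$, the fraction of long sites is at least $\vartheta/2$.
\end{itemize}
This event depends only on the edges of $\widetilde Q_j=Lj+\{-L,\dots,2L\}^d$.

We claim that, given any configuration outside $\widetilde Q_j$, the event $F_j$ fails
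with probability at most $p_L$, where $p_L\to0$. For (a) this is (\ref{eq:pisztora}) and
a union bound. For (b), split a face into residue classes modulo $4k+1$. Within a class
the boxes $x+B_{2k}$ are disjoint. By (\ref{eq:arm}), the indicators of the long sites
in the class dominate independent Bernoulli variables of parameter $\vartheta$. Each
class contains at least $c\sqrt L$ sites. Hoeffding's inequality and a union bound over
the classes prove the claim.

On $F_j$, all long sites of $Q_j$ belong to one cluster. Indeed, a long site $x$ lies in
the crossing cluster of $x+B_k$. If $x'\sim x$, that cluster contains a path of diameter
at least $2k-1$ inside $x'+B_k$, so it meets the crossing cluster of $x'+B_k$. Any other
cluster which meets $Q_j$, say at $x$, is contained in $x+B_k\subset\widetilde Q_j$. Call
these clusters small.

Given $\omega$, the contribution of the small clusters to the sum over a face is
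centered, with variance at most $(L+1)^{d-1}(2k+1)^{d-1}$. The large cluster contributes
at least $\vartheta(L+1)^{d-1}/2$ in absolute value, with the same sign on all faces. So
$Q_j$ can be bad only if the small clusters contribute at least as much on some face.
By Chebyshev's inequality this has probability at most $p'_L=C(k/L)^{d-1}$.

Now keep only the indices $j$ whose coordinates are multiples of $4$. The sets
$\widetilde Q_j$ are then disjoint, and so are the families of small clusters. The
probability that all these blocks are bad is at most
$$\phi\Big(\prod_j\big(1_{F_j^c}+p'_L\big)\Big)\le(p_L+p'_L)^{n/4^d},$$
where $\phi$ is the law of $\omega$. We may take $z_L=(p_L+p_L')^{1/4^d}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theo:sharp}.}
If $\beta\le\beta_c$, the zero field model on $\Z^d$ has a unique Gibbs measure. By
Griffiths' inequality the same is true on $\G_b$. Item 1 follows from Lemma
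\ref{lem:criterion}.

Let $\beta>\beta_c$. We define a measure $P_M$ on the torus of side $4LM$. For
decimation, take $L=b$ and condition the zero field measure on $\sigma_{bi}=\alpha_i$
for all $i$. This fixes $n$ spins, so the density of $P_M$ with respect to the zero
field measure is at most $(1+e^{4d\beta})^n$. For heating, take $L$ odd, assume that $t$
is so large that $\lambda L^d\le1$, and add the field $\lambda\alpha$. The density is
then at most $e^{2n}$. In both cases Lemma \ref{lem:bad} gives
$$P_M(\mbox{all blocks are bad})\le(C_2z_L)^n,$$
with $C_2$ depending only on $d$ and $\beta$.

The measure $P_M$ is a nearest neighbor Markov field, and it is invariant under the
reflections in the planes of sites which carry the faces of the blocks. It is therefore
reflection positive for these reflections. The chessboard estimate of Fr\"ohlich,
Israel, Lieb and Simon (1978), see also Biskup (2009), applies. It states that the
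probability that reflected copies of a block event occur in $m$ given blocks is at most
the probability that they occur in all $n$ blocks, raised to the power $m/n$. Since
badness is preserved by the reflections,
\begin{equation}\label{eq:chess}
P_M(Q_{j_1},\dots,Q_{j_m}\mbox{ are bad})\le(C_2z_L)^m
\end{equation}
for distinct $j_1,\dots,j_m$.

Let $P$ be a limit point of $P_M$ as $M\to\infty$. It satisfies (\ref{eq:chess}), and
its restriction to $\G$ is a Gibbs measure for the field $g^\alpha$. Call two blocks
$*$-adjacent if they intersect. At most $C_3^m$ $*$-connected sets of $m$ blocks contain
or surround a given block, where $C_3=C_3(d)$. For large $L$, all $*$-connected sets of
bad blocks are thus finite almost surely. If $Q_0$ and $Q_j$ are not joined by a path of
adjacent good blocks, then such a set contains or surrounds one of them, see Tim\'ar
(2013). Hence there is $L_0=L_0(d,\beta)$ such that, for $L\geq L_0$ and all $j$,
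$$P(s_0s_j\ne1)\le2\sum_{m\geq1}(C_2C_3z_L)^m\le\frac14,
\qquad\mbox{so that}\qquad P(s_0s_j)\geq\frac12 .$$

On the other hand, $P$ is invariant under the translation by $Le_1$ followed by a global
spin flip. So $P(s_j)=-P(s_0)$ when $j$ is an odd multiple of $e_1$. For all these $j$,
the covariance of $s_0$ and $s_j$ is at least $1/2$. A unique Gibbs measure is tail
trivial, and under it these covariances would tend to $0$. The field $g^\alpha$
therefore has more than one Gibbs measure, and $\nu$ is not Gibbsian by Lemma
\ref{lem:criterion}. For decimation this holds for all $b\geq L_0$. For heating, fix an
odd $L\geq L_0$; it then holds for all $t$ such that $\lambda L^d\le1$.
\hfill$\bullet$

\begin{rem}
Ding, Song and Sun allow infinite values of $g$ in (\ref{eq:dss1}). The proof of item 1
therefore extends to the noise of Cassandro, Galves and L\"ocherbach (2012), which
replaces each spin by $-1$ with probability $p\in(0,1)$. An observed $+1$ acts as the
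field $+\infty$, and an observed $-1$ as the field $\frac12\log p$. The conditional
probability of $\tau_0=+1$ is $1-p$ times that of $\sigma_0=+1$. Their partially observed
Ising field is thus Gibbsian for all $\beta\le\beta_c$, even when its contexts are
infinite.
\end{rem}

\section{Proof of Theorem \ref{theo:two}}\label{sec:two}

A site of $\G_2$ which is adjacent to $2\Z^d$ has exactly one odd coordinate. It has
exactly two neighbors in $2\Z^d$, and $\alpha$ assigns opposite values to them. Thus
$g^\alpha=0$. The hypotheses of the two items of Lemma \ref{lem:criterion} are then
complementary, which proves the first assertion.

For $d=2$, the graph $\G_2$ is the square lattice formed by the sites with two odd
coordinates, with one extra site in the middle of each edge. Summing over the spin $s$
of such a site gives
$$\sum_{s=\pm1}e^{\beta s(\sigma_x+\sigma_y)}
=2\sqrt{\cosh2\beta}\;e^{\beta'\sigma_x\sigma_y},\qquad e^{2\beta'}=\cosh2\beta .$$
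So the Gibbs measures on $\G_2$ at $\beta$ are in bijection with those on $\Z^2$ at
$\beta'$. The latter is unique if and only if $\beta'\le\beta_c(2)$. Since
$e^{2\beta_c(2)}=1+\sqrt2$, the theorem follows.
\hfill$\bullet$

\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Aizenman, M., Barsky, D. J., Fern\'andez, R. (1987). The phase transition in a general
class of Ising-type models is sharp. {\it J. Stat. Phys.} 47, 343--374.

Aizenman, M., Duminil-Copin, H., Sidoravicius, V. (2015). Random currents and continuity
of Ising model's spontaneous magnetization. {\it Comm. Math. Phys.} 334, 719--742.

Aizenman, M., Fern\'andez, R. (1986). On the critical behavior of the magnetization in
high-dimensional Ising models. {\it J. Stat. Phys.} 44, 393--454.

Aizenman, M., Grimmett, G. (1991). Strict monotonicity for critical points in
percolation and ferromagnetic models. {\it J. Stat. Phys.} 63, 817--835.

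Bezuidenhout, C., Grimmett, G., Kesten, H. (1993). Strict inequality for critical values
of Potts models and random-cluster processes. {\it Comm. Math. Phys.} 158, 1--16.

Biskup, M. (2009). Reflection positivity and phase transitions in lattice spin models.
{\it Lecture Notes in Math.} 1970, 1--86. Springer.

Bodineau, T. (2005). Slab percolation for the Ising model. {\it Probab. Theory Related
Fields} 132, 83--118.

Cassandro, M., Galves, A., L\"ocherbach, E. (2012). Partially observed Markov random
fields are variable neighborhood random fields. {\it J. Stat. Phys.} 147, 795--807.

Ding, J., Song, J., Sun, R. (2023). A new correlation inequality for Ising models with
external fields. {\it Probab. Theory Related Fields} 186, 477--492. arXiv:2107.09243.

Dobrushin, R. L., Shlosman, S. B. (1987). Completely analytical interactions:
constructive description. {\it J. Stat. Phys.} 46, 983--1014.

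Duminil-Copin, H., Goswami, S., Raoufi, A. (2020). Exponential decay of truncated
correlations for the Ising model in any dimension for all but the critical temperature.
{\it Comm. Math. Phys.} 374, 891--921.

van Enter, A. C. D., Fern\'andez, R., den Hollander, F., Redig, F. (2002). Possible loss
and recovery of Gibbsianness during the stochastic evolution of Gibbs measures.
{\it Comm. Math. Phys.} 226, 101--130.

van Enter, A. C. D., Fern\'andez, R., Koteck\'y, R. (1995). Pathological behavior of
renormalization-group maps at high fields and above the transition temperature.
{\it J. Stat. Phys.} 79, 969--992.

van Enter, A. C. D., Fern\'andez, R., Sokal, A. D. (1993). Regularity properties and
pathologies of position-space renormalization-group transformations: scope and
limitations of Gibbsian theory. {\it J. Stat. Phys.} 72, 879--1167.

Friedli, S., Velenik, Y. (2017). {\it Statistical Mechanics of Lattice Systems.}
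Cambridge University Press.

Fr\"ohlich, J., Israel, R., Lieb, E. H., Simon, B. (1978). Phase transitions and
reflection positivity I. {\it Comm. Math. Phys.} 62, 1--34.

Georgii, H.-O. (1988). {\it Gibbs Measures and Phase Transitions.} de Gruyter.

Griffiths, R. B., Pearce, P. A. (1979). Mathematical properties of position-space
renormalization-group transformations. {\it J. Stat. Phys.} 20, 499--545.

Grimmett, G. (2006). {\it The Random-Cluster Model.} Springer.

Haller, K., Kennedy, T. (1996). Absence of renormalization group pathologies near the
critical temperature. Two examples. {\it J. Stat. Phys.} 85, 607--637.

Israel, R. B. (1981). Banach algebras and Kadanoff transformations. In {\it Random
Fields (Esztergom, 1979)}, Vol. II, 593--608. North-Holland.

Kozlov, O. K. (1974). Gibbs description of a system of random variables. {\it Problems
Inform. Transmission} 10, 258--265.

Martinelli, F., Olivieri, E. (1993). Some remarks on pathologies of
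renormalization-group transformations for the Ising model. {\it J. Stat. Phys.} 72,
1169--1177.

Martinelli, F., Olivieri, E. (1995). Instability of renormalization-group pathologies
under decimation. {\it J. Stat. Phys.} 79, 25--42.

Pisztora, A. (1996). Surface order large deviations for Ising, Potts and percolation
models. {\it Probab. Theory Related Fields} 104, 427--466.

Preston, C. J. (1974). An application of the GHS inequalities to show the absence of
phase transition for Ising spin systems. {\it Comm. Math. Phys.} 35, 253--255.

Sullivan, W. G. (1973). Potentials for almost Markovian random fields. {\it Comm. Math.
Phys.} 33, 61--74.

Tim\'ar, \'A. (2013). Boundary-connectivity via graph theory. {\it Proc. Amer. Math.
Soc.} 141, 475--480.

Yang, C. N. (1952). The spontaneous magnetization of a two-dimensional Ising model.
{\it Phys. Rev.} 85, 808--816.

\endgroup
\end{document}
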